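\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lm}{\Lambda}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\calA}{\mathcal A}
\newcommand{\calK}{\mathcal K}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}.}

\begin{document}
\title{Singularity formation for the nonrelativistic Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that classical solutions of the nonrelativistic Vlasov--Maxwell system in one and one-half dimensions can break down in finite time. The plasma has two species, the initial densities are of class $C^{1,\alpha}$, the initial fields are smooth, and all data are compactly supported. The densities, the fields and the velocity support remain bounded, while the gradient of the magnetic field does not. The singularity comes from an infinite sequence of resonant interactions, which we control by velocity averaging in time.
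\end{abstract}

\section{Introduction}
This paper concerns the global regularity problem for the nonrelativistic \textit{Vlasov--Maxwell} system. Let $f_\pm(t,x,v_1,v_2)\ge0$ be the densities of two species with unit mass and charges $\pm1$, where $x\in\R$. With the speed of light equal to one, the system in ``one and one-half dimensions'' is
\begin{equation}\tag{VM}\label{eq:VM}
\left\{\begin{aligned}
&\rd_tf_\pm+v_1\rd_xf_\pm\pm(E_1+v_2B)\rd_{v_1}f_\pm\pm(E_2-v_1B)\rd_{v_2}f_\pm=0,\\
&\rd_xE_1=\rho,\quad \rd_tE_1=-j_1,\quad \rd_tE_2+\rd_xB=-j_2,\quad \rd_tB+\rd_xE_2=0,\\
&(\rho,j_1,j_2)=\iint(1,v_1,v_2)(f_+-f_-)\,dv_1dv_2 .
\end{aligned}\right.
\end{equation}
It describes planar solutions of the three-dimensional system and is the simplest reduction that retains electromagnetic waves. A \textit{classical solution} is one with $f_\pm,E,B\in C^1$ and compact support, locally uniformly in time.

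\subsection{Main Result}

\subsubsection{Finite-time singularity formation}
In three dimensions, the nonrelativistic system has local smooth solutions \cite{Wol,Deg,Asa} and global weak solutions \cite{DL}. Much more is known when $v$ is replaced by the relativistic velocity. Glassey and Strauss \cite{GSt} showed that a classical solution continues while its momentum support is bounded. Glassey and Schaeffer \cite{GSc} proved global regularity in one and one-half dimensions for $C^1$ densities and $C^2$ fields. Global regularity for one species in three dimensions is the subject of the recent preprint \cite{OAI}.

The theorems of \cite{GSt,GSc} use the fact that particles are slower than light, which makes the fields smoother than their sources; see \cite{BGP}. In \eqref{eq:VM}, particles with $|v_1|=1$ travel with the waves and this gain is lost. For the nonrelativistic problem in one and one-half dimensions, Glassey, Pankavich and Schaeffer \cite{GPS} bounded the supports, estimated derivatives away from $|v_1|=1$, and obtained global solutions for densities even in $v_2$. To our knowledge, it has remained open whether general classical solutions are global. We answer this in the negative.

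\begin{theorem}\label{thm:main}
There exist $\alpha>0$, $T_*\in(0,1)$ and initial data
\[
0\le f_{\pm,0}\in C^{1,\alpha}_c(\R\times\R^2),\qquad E_{1,0}=0,\qquad E_{2,0},B_0\in C_c^\infty(\R),
\]
with $\rho_0=0$, for which \eqref{eq:VM} has a unique classical solution on $[0,T_*)$ and
\[
\limsup_{t\to T_*}\nrm{\rd_xB(t)}_{L^\infty}=\infty .
\]
The functions $f_\pm,E,B$ and the supports of $f_\pm$ are bounded uniformly on $[0,T_*)$.
\end{theorem}

\begin{remark}
The data belong to the regularity class of \cite{GSc}. Hence both that theorem and the continuation criterion of \cite{GSt} fail without relativistic velocities. Our exponent $\alpha$ is very small. We do not treat $C^\infty$ densities, or one species in a fixed background.
\end{remark}

\subsubsection{Ideas of the proof}
In the frame moving with the light, a right-moving wave is a static potential. Suppose that it is a double well. We place a bunch of height $\eps$ and diameter $r$ at the saddle. The bunch is stretched into a filament of thickness $h\ll r^2$ along the separatrix, and it turns around at a point which does not depend on the canonical momentum. There it emits a wave with gradient $\eps h^{-1/2}$. If $\eps=r^{1+\beta}$, then the bunch is small in $C^{1,\alpha}$, and yet this gradient can be made large. We shape the bunch so that the emitted wave is a smaller and much steeper double well. A smooth pulse then removes the particles, a second bunch cancels the constant part of the force, and the process repeats. The durations of the stages are summable.

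To control the self-consistent field we follow Choi and Jeong \cite{CJ}. For the Vlasov--Riesz system, they observed that the force is only needed after integration in time, so that the gain from velocity averaging \cite{GLPS,DL} lets one absorb a term which would otherwise be too singular. Here the wave equation supplies the time integration. Averaging gives the sharp bound $\eps h^{-1/2}$, up to a logarithm, and the absorption argument gives polynomial bounds on second derivatives, which keep each stage short. The general plan of superposing layers, each amplified by the preceding ones, is due to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} for the Euler equations, where $C^{1,\alpha}$ blow-up was first proved by Elgindi \cite{Elg}.

\section{A priori estimates}

\subsection{The moving frame}
We look for solutions with $f_-(t,x,v_1,v_2)=f_+(t,x,v_1,-v_2)$ and $E_1=0$, so that $\rho=j_1=0$. Write $E_2=-\rd_tA$ and $B=\rd_xA$. Then $p=v_2+A$ is constant along the characteristics of $f_+$. Put $y=x-t$ and $w=v_1-1$, and regard $f=2f_+$ as a function of $(t,y,w,p)$. From now on $\rd_t$ is taken at fixed $y$. With
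\[
v=p-A,\qquad B=A_y,\qquad L=A_t,\qquad R=L-2B,\qquad F=vB,
\]
the system becomes
\begin{equation}\label{eq:sys}
f_t+wf_y+Ff_w=0,\qquad L_t-2L_y=j,\qquad R_t=j,\qquad j=\iint vf\,dwdp .
\end{equation}
Along characteristics,
\begin{equation}\label{eq:energy}
\frac{d}{dt}\frac{w^2+v^2}{2}=-vL .
\end{equation}
Throughout the construction, time intervals have length at most one, $|B|,|L|\le1$, and $|w|\le1$, $\frac12\le v\le2$ on the supports. We assume this in the first two lemmas below.

A \textit{bunch} is a nonnegative compactly supported solution $\phi$ of the first equation in \eqref{eq:sys}, in a given field. Its contributions to the fields over a given time interval are
\[
R[\phi]=\int j_\phi(t',y)\,dt',\qquad L[\phi]=\int j_\phi(t',y+2(t-t'))\,dt',\qquad B[\phi]=\tfrac12(L[\phi]-R[\phi]).
\]
Since $|w|<2$, we have $L[\phi](t,y)=0$ if $\phi(t)$ lies to the left of $y$. Each particle crosses a left-moving ray at most once, so $|L[\phi]|$ is at most twice the mass of $\phi$. We write $\nrm\phi=\int\sup_{t,y,w}|\phi|\,dp$. The \textit{Jacobian} of a characteristic means the norm of the derivative of the $(y,w)$-flow between any two of the times considered.

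\subsection{Averaging lemma}

\begin{lemma}\label{lem:avg}
Let $\phi$ be a Lipschitz solution of $\phi_t+w\phi_y+F\phi_w=q$, and let $d(t)$ be the minimum of $|w|$ on the support of $\phi(t)$. For $0<\delta<\frac12$ and almost every $y$,
\begin{equation}\label{eq:avg}
\Big|\int_{t_1}^{t_2}\!\!\iint v\phi_y\,dwdpdt\Big|\lesssim\delta(t_2-t_1)\nrm{\phi_y}+|\log\delta|(\nrm\phi+\nrm q)+\nrm\phi\int\frac{|B(t,y)|}{\max\{\delta,d(t)\}}\,dt .
\end{equation}
The last integral runs over the times at which $\phi(t,y,\cdot)\not\equiv0$. The first term can be omitted if $d\ge2\delta$. If the left side is integrated along a left-moving ray instead, it is $\lesssim\nrm\phi+\nrm q$.
\end{lemma}

\begin{proof}
Let $\theta(w)$ be a cutoff equal to $0$ for $|w|\le\delta$ and to $1$ for $|w|\ge2\delta$. The part $(1-\theta)\phi_y$ gives the first term. For the rest, use
\[
\theta v\phi_y=\frac\theta w\big(-(v\phi)_t-L\phi-vF\phi_w+vq\big)
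\]
and integrate by parts in $t$ and $w$. We have $\int_{|w|\le1}\theta/|w|\lesssim|\log\delta|$ and $\int_{|w|\ge d}|(\theta/w)'|\lesssim1/\max\{\delta,d\}$. Along a ray the denominator is $w+2\ge1$, and no cutoff is needed.
\end{proof}

For a bunch, $\rd_yj_\phi=\iint(v\phi_y-B\phi)\,dwdp$. Thus \eqref{eq:avg} bounds $\rd_yR[\phi]$, and
\begin{equation}\label{eq:easy}
|R[\phi]|+|L[\phi]|+|\nabla_{t,y}L[\phi]|\lesssim\nrm\phi .
\end{equation}

\begin{lemma}\label{lem:C2}
Let $J\ge2$. Suppose that $|B_y|\le J$ and $|B_{yy}|\le M$, that the characteristics of a bunch $\phi$ have Jacobian at most $J$, and that $\nrm{\phi}_{W^{2,\infty}}\le J$ at some time. Then $\nrm{\phi(t)}_{W^{2,\infty}}\lesssim J^C(1+M)$ and
\begin{equation}\label{eq:absorb}
|\rd_y^2B[\phi]|\lesssim J^C\big(\delta(1+M)+\delta^{-1}\big)\qquad\text{for all }0<\delta<\tfrac12 .
\end{equation}
Moreover, a $W^{2,\infty}$ bunch supported in $|w|\ge d$ satisfies $|\rd_y^2B[\phi]|\lesssim d^{-1}(1+\sup|B_y|)\sup_t\nrm{\phi(t)}_{C^1}$.
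\end{lemma}

\begin{proof}
The $p$-derivative and the second derivatives of the flow solve the linearized equation with sources of size $J^C(1+M)$, and $M$ enters only the second derivatives. This gives the first bound. For the others, apply Lemma \ref{lem:avg} to $\phi_y$, with $q=-F_y\phi_w$.
\end{proof}

\subsection{Linearized characteristics}
If a particle stays away from equilibria and the force is nearly static, its Jacobian is polynomial in $|F_y|$ rather than exponential.

\begin{lemma}\label{lem:frame}
Let $y'=w$, $w'=F(t,y)$ on an interval of length at most $T$, and set $Z=(w,F)$. Suppose that $z_0\le|Z|\le z_1$, $|F_y|\le Q$ and $|F_t|\le\nu$ along the trajectory, where $T,Q\ge1$. Suppose also that $\mu=\nu QT^2z_1/z_0^2$ is smaller than a universal constant. If $\xi$ solves the linearized equation and $|\xi(t_0)-\kappa Z(t_0)|\le\zeta z_0^2/|Z(t_0)|$, then
\[
|\xi(t)-\kappa Z(t)|\lesssim(QT\zeta+\mu|\kappa|)\,|Z(t)| .
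\]
In particular, the Jacobian is $\lesssim QT(z_1/z_0)^2$.
\end{lemma}

\begin{proof}
The vector $Z$ solves the linearized equation with source $(0,F_t)$. Write $\xi=aZ+bZ^\perp/|Z|^2$. Then $b=Z\wedge\xi$, and
\[
|b'|=|F_t\xi_1|\lesssim\nu(z_1|a|+|b|/z_0),\qquad |a'|\lesssim\nu|a|/z_0+Q|b|/z_0^2 .
\]
At $t_0$ we have $|a-\kappa|\le\zeta$ and $|b|\le\zeta z_0^2$. The first inequality gives $\sup|b|/z_0^2\lesssim\zeta+\nu Tz_1z_0^{-2}\sup|a|$. The second then gives $\sup|a-\kappa|\lesssim QT\zeta+\mu\sup|a|$. We absorb the last term. For the Jacobian, take $\kappa=0$.
\end{proof}

\subsection{Existence and uniqueness}\label{subsec:lwp}
We use two standard facts. First, smooth compactly supported data for \eqref{eq:sys} have a local smooth solution, depending continuously on the data, which continues while $B,L,B_y$ and the support are bounded. Indeed, the fields are integrals of $j$ along light rays, so iteration along characteristics applies. A bound on $B_y$ controls $\nabla f$, and higher derivatives satisfy linear inequalities.

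Second, classical solutions of \eqref{eq:VM} are unique. The difference of two densities is bounded in $L^\infty$ by the time integral of the difference of the fields, and conversely, so Gr\"onwall's inequality applies.

\section{Amplification of the field}

\subsection{Profile and parameters}
Fix an even cutoff $0\le\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. For $g\in C_c^\infty(\R)$, define
\[
\Psi(x)=\int_\R\frac{g(x+\omega^2/2)-g(0)}{x+\omega^2/2}\,d\omega,\qquad G(Y)=\int_0^Y\Psi(-Y')\,dY' .
\]

\begin{lemma}
There is $g\ge0$ for which $G$ is arbitrarily close to $Y-Y^3$ in $C^1([-3,3])$.
\end{lemma}

\begin{proof}
Let $I\gamma(x)=\int\gamma(x+\omega^2/2)\,d\omega$. In polar coordinates, $I^2\gamma(x)=2\pi\int_x^\infty\gamma$. Take $\Pi\in C_c^\infty$ equal to $1-3x^2$ on $[-3,3]$, and let $\gamma$ be $-I\Pi'/2\pi$, smoothly cut off to the left of $-4$. Then $\gamma\in C_c^\infty$ and $I\gamma=\Pi$ on $[-3,3]$. Set $g(E)=E\gamma(E)+a\chi(E/k)$ with $a=\sup|E\gamma|$. For large $k$ we have $g\ge0$ and $\Psi=\Pi+O(ak^{-1/2})$ on $[-3,3]$.
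\end{proof}

We fix such a $g$. The force $G$ then has a saddle at $0$ with $G'(0)$ close to $1$. Its two homoclinic loops turn near $\pm\sqrt2$, where $|G|$ is close to $\sqrt2$. Let $R_0\ge4$ bound the supports of $g$ and $\chi$.

We choose in order a small $\eta>0$, the number $\beta=\eta/100$, a large $C_0$, a large $N$, and a small $\ell_1$. Implicit constants do not depend on $n$ or $\ell_1$, and $o(1)$ tends to zero with $\ell_1$, uniformly in $n$. Set
\begin{gather*}
\Lm_1=|\log\ell_1|^{10},\qquad\Lm_{n+1}=\Lm_n^{10},\qquad Q_n=\Lm_n^3,\qquad K_n=\Lm_{n+1}^2/\Lm_n^2,\\
\tau_n=\Lm_{n+1}^{-10},\qquad V_n=\ell_n^{1/100},\qquad r_n=\ell_n^N,\qquad\eps_n=r_n^{1+\beta}.
\end{gather*}
The length $\ell_{n+1}$ is determined in stage $n$ and satisfies $r_n^3\le\ell_{n+1}\le r_n^2$. Consequently,
\begin{equation}\label{eq:hier}
|\log r_n|\le\Lm_n^{1/5},\qquad \log\Lm_{n+1}=o(1)\,|\log\ell_n|,
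\end{equation}
and the last $o(1)$ also tends to zero as $n\to\infty$.

Stage $n$ takes place near a point $y_n$. Emission occurs on a time interval $[s_n,b_n]$, and we put
\[
c_n=b_n+0.8\tau_n,\qquad s_{n+1}=b_n+\tau_n,\qquad c_0=s_1=0,\qquad\underline y_n=y_n-3\ell_n .
\]

\subsection{Pulses}
Fix a smooth nondecreasing $\Theta$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$, with $|\Theta(\sigma)-\sigma|\le10^{-3}$ on $[0,1]$. Define
\[
P_n(t,y)=V_n\Theta\Big(\frac{t-b_n+(y-y_n)/2}{\tau_n}\Big),\qquad P_0=0.
\]
The potential $-2P_n$ is a free left-moving wave, with $R=0$ and $B=-\rd_tP_n$. For $|y-y_n|\le V_n$, this field vanishes unless $b_n<t<s_{n+1}$.

Consider any field with $|B_y|\le Q_{n+1}$ on $[b_n,s_{n+1}]$ which satisfies
\begin{align}
|B+\rd_tP_n|(t,y_n)&\le\Lm_n^5\ell_n&&\text{on }[b_n,c_n],\label{eq:ref1}\\
|B+\rd_tP_n|(t,y_{n+1})&\le\ell_{n+1}&&\text{on }[c_n,s_{n+1}],\label{eq:ref2}
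\end{align}
where $|y_{n+1}-y_n|\le2\ell_n$. Since $Q_{n+1}\tau_n=o(1)$, Jacobians are at most $2$. On either interval, denote the reference point by $\bar y$ and the right side by $\nu$. If a characteristic has $v=1+o(1)$, and $|y-\bar y|+|w|\le d$ at a time $t_0$, then
\begin{equation}\label{eq:kick}
w(t)=w(t_0)-(1+o(1))\big(P_n(t,\bar y)-P_n(t_0,\bar y)\big)+o(d)+O(\tau_n\nu).
\end{equation}
This follows by integrating $w'=vB$, using $|y-\bar y|\le d+\tau_n\sup|w|$ and the monotonicity of $P_n$.

We will meet three kinds of characteristics. Let $\sigma=(t-b_n)/\tau_n$. By \eqref{eq:kick}, up to errors of at most $2\cdot10^{-3}$ they are as follows.
\begin{center}
\begin{tabular}{l|l|l|l}
kind&condition&$(y-y_n)/V_n\tau_n$&$w/V_n$\\\hline
outgoing&$|y-y_n|\le2\ell_n$, $|w|\lesssim\Lm_n\ell_n$ at $b_n$&$-\sigma^2/2$&$-\sigma$\\
returning&starts at $(-0.05,0.4)+o(1)$ at $b_n$&$-0.05+0.4\sigma-\sigma^2/2$&$0.4-\sigma$\\
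incoming&$|y-y_{n+1}|+|w|\lesssim V_{n+1}$ at $s_{n+1}$&$-(1-\sigma)^2/2$&$1-\sigma$
\end{tabular}
\end{center}
At time $c_n$, all three are to the left of $y_n-10^{-2}V_n\tau_n$, and the incoming ones are so throughout $[b_n,c_n]$. A returning characteristic visits $\{y\ge\underline y_n\}$ during a single time interval, which contains $\sigma=0.4$.

An outgoing characteristic crosses $\underline y_n$ exactly once. Indeed, \eqref{eq:kick} gives
\begin{equation}\label{eq:out}
w=-(1+o(1))P_n(t,y_n)+O(\Lm_n\ell_n)\qquad\text{on }[b_n,c_n].
\end{equation}
To reach $\underline y_n$ it needs $P_n\gtrsim\ell_n/\tau_n\gg\Lm_n\ell_n$, and from then on $w<0$. In the same way, an incoming characteristic with $|y-y_{n+1}|+|w|\le\ell_{n+1}$ at time $s_{n+1}$ crosses $\underline y_{n+1}$ exactly once. One with $w(s_{n+1})\gtrsim V_{n+1}$ has $w\gtrsim V_{n+1}$ throughout.

\subsection{One stage}
We call $(B_n,y_n)$ \textit{admissible} if $B_n\in C_c^\infty(\R)$, $B_n(y_n)=0$, and
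\begin{gather}
|B_n|\le2\ell_1^{1/2}-\ell_n^{1/2},\qquad|B_n'|\le Q_n/2,\qquad|B_n''|\le\ell_n^{-C_0},\label{eq:adm1}\\
\big|\Lm_n^{-2}B_n'(y_n+\ell_nY)-G'(Y)\big|\le\Lm_n^{-1}\qquad\text{for }|Y|\le3.\label{eq:adm2}
\end{gather}
We start with $y_1=0$ and $B_1(y)=\Lm_1^2\ell_1\chi(y/3\ell_1)G(y/\ell_1)$.

The \textit{$n$-th auxiliary problem} is \eqref{eq:sys} on $[c_{n-1},c_n]$. Its initial fields are those of the free wave
\[
A^0=\int^yB_n-2P_{n-1}-2P_n ,
\]
whose additive constant only shifts $p$. It contains two bunches: the \textit{emitter} $f_n^e$, present from time $c_{n-1}$, and the \textit{sheet} $f_n^s$, added at time $b_n$.

\begin{proposition}\label{prop:stage}
Let $(B_n,y_n)$ be admissible. One can choose $b_n$, $f^e_n$ and $f^s_n$ so that the auxiliary problem has a solution, smooth before and after $b_n$, and $B_{n+1}=-R(c_n)/2$ is admissible for some $y_{n+1},\ell_{n+1}$ with $|y_{n+1}-y_n|\le2\ell_n$ and $r_n^3\le\ell_{n+1}\le r_n^2$. Moreover:
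\begin{enumerate}
\item[(i)] We have $|B_y|\le Q_n$ up to time $s_n$ and $|B_y|\le Q_{n+1}$ up to time $c_n$. The bound \eqref{eq:ref1} holds, and so does \eqref{eq:ref2} with $n-1$ in place of $n$. Also $|B(s_n,y_n)|\le\ell_n$ and $B_y(s_n,y_n)\ge\Lm_n^2/2$.
\item[(ii)] We have $b_n-s_n\lesssim|\log r_n|/\Lm_n$. At time $s_n$ the emitter lies in $|y-y_n|+|w|\le\ell_n$. On $[s_n,b_n]$ it lies in $|y-y_n|\le2\ell_n$, $|w|\lesssim\Lm_n\ell_n$, its Jacobians are at most $r_n^{-2}$, and its contribution to $R_y$ is $\lesssim\Lm_{n+1}^2|\log r_n|$.
\item[(iii)] We have $\nrm{f_n^e}\lesssim\Lm_n^2\eps_n$. The $C^1$ norms of the emitter on $[c_{n-1},s_n]$ and of the sheet on $[b_n,c_n]$ are $\lesssim\ell_n^{0.9}$. The $C^2$ norms of both bunches and $|B_{yy}|$ are at most $r_n^{-C}$. The characteristics of the sheet are returning.
\item[(iv)] Transport $f_n^e(b_n)$ by any field satisfying \eqref{eq:ref1} and $|B_y|\le Q_{n+1}$. Then its contribution to $R_y$ over $[b_n,t]$, for $t\le c_n$, is $\lesssim\Lm_{n+1}^{-2}$.
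\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $n$ where possible. We write $X\preceq X'$ if $X\le\ell^{-C}X'$ with $C$ independent of $N$. We take $N$ so large that all such factors $\ell^{-C}$ are at most $r^{-\beta/2}$. By \eqref{eq:hier}, powers of $\Lm$, $K$ and $|\log r|$ are $\preceq1$. We use the variables
\[
Y=\frac{y-y_n}{\ell},\qquad W=\frac{w}{\Lm\ell},\qquad S=\Lm(t-s_n),\qquad f=2\Lm^2\hat f,
\]
and in these variables forces are measured in units of $\Lm^2\ell$.

\step{Step I: The unperturbed dynamics}
Between the pulses, $A^0$ is a function of $Y$ alone on $|Y|\le3$. Let $p_n=1+A^0(0)$, and consider $|p-p_n|\le\ell$. By admissibility, the unperturbed force $F_p(Y)$ satisfies $F_p'=G'+O(\Lm^{-1})$ and $|F_p''|\preceq1$. Its potential is
\[
U_p(Y)=\frac{(A^0(0)-A^0(Y))\,(2p-A^0(0)-A^0(Y))}{2(\Lm\ell)^2}.
\]
Hence $U_p=(1+O(\ell))U_{p_n}$, and \textit{the left turning point $Y_*$ of the separatrix does not depend on $p$}. Put
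\[
\lambda_p=F_p'(0)^{1/2},\qquad\varphi_p=F_p(Y_*)\in[1,2],\qquad u=W+\lambda_pY,\qquad s=\tfrac12(W-\lambda_pY),\qquad\varrho=r^\eta .
\]
The linearized flow at the saddle is $u'=\lambda_pu$, $s'=-\lambda_ps$, with energy $us$.

Let $\Gamma_\pm(S)$ be the homoclinic orbits, leaving the saddle through $u=\pm\varrho$ at $S=0$. Let $t_p$ be the time at which $\Gamma_-$ reaches $Y_*$. We have $F_p(Y)=\lambda_p^2Y(1+O(|Y|+\Lm^{-1}))$ and $|\log r|\le\Lm$. Therefore, up to constant factors,
\begin{equation}\label{eq:sep}
e^{\lambda_pt_p}\approx\varrho^{-1},\qquad|\Gamma_\pm'(S)|\approx\min\{\varrho e^{\lambda_pS},\varrho^{-1}e^{-\lambda_pS}\}\qquad\text{for }0\le S\lesssim|\log r|.
\end{equation}
Set $h_p(S)=r\varrho\,e^{-\lambda_p(S-t_p)}$. We omit the subscript when $p=p_n$, and define $h,T$ and the new parameters by
\begin{equation}\label{eq:choice}
\frac{\varphi\eps}{\lambda\sqrt h}=K,\qquad h_{p_n}(T)=h,\qquad b_n=s_n+\frac T\Lm,\qquad y_{n+1}=y_n+\ell Y_*,\qquad\ell_{n+1}=\frac{\ell h}\varphi .
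\end{equation}
Then $r^{2+3\beta}\le h\le r^{2+2\beta}$ and $T\approx|\log r|$. The numbers $\lambda_p,\varphi_p,t_p$ vary with $p$ by relative amounts $O(\ell)$. Thus $h_p(T)=h(1+O(\ell T))$ and $e^{\lambda_pT}\approx r/h$.

\step{Step II: The emitter and its approach}
Let $\psi(p)\ge0$ be a bump of integral one and width $\ell$, centered at $p_n$, and let
\[
\hat f^\sharp=\eps\,\psi(p)\,g(-s/r)\,\chi(u/r).
\]
We define $f^e(c_{n-1})$ by transporting $f^\sharp$ backward from $s_n$ in the field $A^0$. For $n=1$, this just means $f^e(0)=f^\sharp$.

On $[c_{n-1},s_n]$, Jacobians are at most $2$ as long as $|B_y|\le Q_n$. For each $p$ the support of $f^e$ then has diameter $\preceq r$, and $|\nabla f^e|\preceq\eps/r$. Hence $|j|\preceq\eps r$ and $|j_y|\preceq\eps$, and the mass is $\preceq\eps r^2$. With \eqref{eq:easy}, the perturbations of $B$ and $B_y$ are $\preceq\eps r$ and $\preceq\eps$. This closes the bound on $B_y$.

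The true and unperturbed characteristics therefore differ by $\preceq\eps r$. Since $|B_n''|\preceq1$, their derivatives differ by $\preceq\eps$. At $S=0$ we conclude that
\begin{equation}\label{eq:blob}
|\nabla_{Y,W}(\hat f-\hat f^\sharp)|\lesssim r^{1/2}\,\frac{\eps\psi}r,\qquad\operatorname{supp}\hat f\subset\{|u|,|s|\le(R_0+o(1))r\}.
\end{equation}
This proves the assertions of (i) and (ii) up to time $s_n$. The $C^1$ norm of $f^e$ on this interval is $\preceq r^\beta$, hence at most $\ell$.

\step{Step III: Closing the a priori estimate during emission}
Consider a characteristic starting at $S=0$ from a point $(u_0,s_0)$ of the box $\mathcal B=\{|u|,|s|\le3R_0r\}$. The perturbations of $L$ and $A$ are $\preceq\eps r^2$, by the mass bound. So \eqref{eq:energy} gives
\begin{equation}\label{eq:level}
W^2/2+U_p(Y)=u_0s_0+O(r^{5/2})\qquad\text{for }0\le S\le T .
\end{equation}
In particular $|Y|\le2$, and each section of the support at fixed $(Y,p)$ has length $\lesssim r$. It follows from this and \eqref{eq:easy} that the true force satisfies
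\begin{equation}\label{eq:force}
|F-F_p|\le r^2,\qquad|F_S|\le r .
\end{equation}
We make the bootstrap assumption
\begin{equation}\label{eq:boot}
|F_Y-F_p'|\le K^2\quad\text{for }|Y|\le2,\qquad|F_Y-F_p'|\le\varrho^{1/3}\quad\text{for }|Y|\le\varrho .
\end{equation}

Let $S_e$ be the first time at which $|u|=\varrho$. Before $S_e$, the equations for $u$ and $s$ are the linear ones, with errors $\preceq u^2+s^2+r^2$. Variation of constants gives
\begin{equation}\label{eq:lin}
|s|\lesssim r+\varrho^{1/2}\sup_{[0,S]}|u|,\qquad e^{-\lambda_pS}u=u_0+O(\varrho^{1/2}|u_0|+r^{7/4}).
\end{equation}
If $S_e\le T$, then $|u_0|\gtrsim\varrho h/r\ge r^{5/4}$, and
\begin{equation}\label{eq:exit}
|u_0|e^{\lambda_pS_e}=\varrho(1+O(\varrho^{1/2})),\qquad\lambda_p(T-S_e)\le(\eta+4\beta)|\log r| .
\end{equation}
By \eqref{eq:level}, the exit point is within $O(r^2/\varrho)$ of $\Gamma_\pm(0)$. The unperturbed flow has a bounded Lipschitz constant. For small $\eta$, Gr\"onwall's inequality and \eqref{eq:force} therefore give
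\begin{equation}\label{eq:shadow}
(Y,W)(S)=\Gamma_\pm(S-S_e)+O(r^{3/2})\qquad\text{for }S_e\le S\le T .
\end{equation}
On this interval, \eqref{eq:sep} and \eqref{eq:exit} show that $Z=(W,F)$ satisfies $\varrho\lesssim|Z|\lesssim\min\{1,|u_0|e^{\lambda_pS}\}$.

Next, let $\xi$ solve the linearized equation, with components $\xi^u,\xi^s$. Before $S_e$ we have $F_Y=\lambda_p^2+O(\varrho^{1/3})$, and so
\[
\xi^u(S)=e^{\lambda_pS}\big(\xi^u(0)+O(\varrho^{1/3}T|\xi(0)|)\big),\qquad|\xi^s(S)|\lesssim\big(e^{-\lambda_pS}+\varrho^{1/3}e^{\lambda_pS}\big)|\xi(0)| .
\]
At time $S_e$, the components of $Z$ are $(\lambda_pu,0)+O(\varrho^{3/2})$. We can thus apply Lemma \ref{lem:frame} with
\[
\kappa=\frac{\xi^u(0)}{\lambda_pu_0},\qquad\zeta\approx\varrho^{1/3}T\frac{|\xi(0)|}{|u_0|},\qquad z_0\approx\varrho,\qquad z_1\approx1,\qquad Q\approx K^2,\qquad\nu=r .
\]
It yields
\begin{equation}\label{eq:jacobi}
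\xi(S)=\frac{\xi^u(0)}{\lambda_pu_0}Z(S)+O\Big(\varrho^{1/4}\frac{|\xi(0)|}{|u_0|}|Z(S)|\Big)\qquad\text{for }S_e\le S\le T .
\end{equation}
In all cases, $|\xi(S)|\lesssim e^{\lambda_pS}|\xi(0)|\lesssim(r/h)|\xi(0)|$. Since the flow preserves area, this gives the Jacobian bound in (ii). The vector $(\hat f_W,-\hat f_Y)$ solves the linearized equation, so
\begin{equation}\label{eq:grad}
|\nabla_{Y,W}\hat f|\lesssim\eps\psi/h .
\end{equation}

We now use the averaging lemma. At a point where $|F|\lesssim a$, it bounds the contribution to $R_y/\Lm^2$ by
\[
CT\Big(\frac{\delta\eps}h+\eps+\frac{a\eps}\delta\Big)\lesssim a^{1/2}KT,\qquad\delta=(ah)^{1/2},
\]
where $\delta$ is measured in the variable $W$. We take $a=1$ in general and $a=\varrho$ for $|Y|\le\varrho$. The contributions of $L$ and of Step II are $\preceq\eps$. This improves \eqref{eq:boot}. Hence the solution exists up to $b_n$, and (ii) holds.

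\step{Step IV: The emitted field}
Fix $y=y_{n+1}+\ell_{n+1}Y'$ with $|Y'|\le3$, so that $Y-Y_*=hY'/\varphi$. Put $e=W^2/2-\varphi_p(Y-Y_*)$.

Suppose that a characteristic from $\mathcal B$ passes through $(S,Y,W)$. By \eqref{eq:level}, $|W|\lesssim r$. By \eqref{eq:shadow}, it follows $\Gamma_-$ and $S-S_e=t_p+O(r)$. Then \eqref{eq:exit} and \eqref{eq:level} give
\begin{equation}\label{eq:label}
u_0=-\frac{h_p(S)}r\big(1+O(\varrho^{1/2})\big),\qquad\frac{s_0}r=-\frac e{h_p(S)}+O(\varrho^{1/2}).
\end{equation}
Conversely, every point of the connected set
\[
\Sigma=\{(S,W):S\le T,\ h_p(S)\le2R_0r^2,\ |e|\le2R_0h_p(S)\}
\]
comes from $\mathcal B$. Indeed, the set of points of $\Sigma$ which do is closed. It is relatively open by \eqref{eq:label}, and it contains a point on the characteristic with $u_0=s_0=-r$.

We apply \eqref{eq:jacobi} to $\xi=(\hat f_W,-\hat f_Y)$, for which $\xi^u=\lambda_p\hat f_s$. With \eqref{eq:blob} and \eqref{eq:label}, we find
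\[
-\hat f_Y=\frac{\varphi_p\eps\psi}{h_p(S)}\,g'\Big(\frac e{h_p(S)}\Big)\chi\Big(\frac{h_p(S)}{r^2}\Big)+O\Big(\varrho^{1/4}\frac{\eps\psi}h\Big)
\]
on $\Sigma$. Off $\Sigma$, both $\hat f_Y$ and the main term vanish. The integral of the error in $(S,W,p)$ is $\lesssim\varrho^{1/4}\eps rT/h\le r^\beta$.

In the main term, substitute $h_p(S)=qh_p(T)$ and $W=h_p(T)^{1/2}\omega$. Let $x=-\varphi_p(Y-Y_*)/h_p(T)=-Y'+O(\ell T)$. Replacing $\chi$ by $1$ costs a relative error $\lesssim\int_{q\gtrsim r^2/h}q^{-3/2}dq\lesssim r^\beta$. What remains is
\[
\frac{\varphi_p\eps\psi}{\lambda_p\sqrt{h_p(T)}}\int_\R\int_1^\infty g'\Big(\frac{x+\omega^2/2}q\Big)\frac{dq}{q^2}\,d\omega=\frac{\varphi_p\eps\psi}{\lambda_p\sqrt{h_p(T)}}\,\Psi(x).
\]
The contribution of $[s_n,b_n]$ to $-R_y/2$ is $-\Lm^2\iiint v\hat f_Y\,dWdpdS$, up to an error $\preceq\eps$, and $v=1+O(\ell)$. By \eqref{eq:choice}, it equals
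\begin{equation}\label{eq:profile}
\Lm_{n+1}^2\big(G'(Y')+O(\ell T)\big).
\end{equation}

\step{Step V: Removing the emitter and the constant force}
We first prove (iv). The emitter is outgoing, and \eqref{eq:grad} gives $\nrm{f_y^e}\lesssim\Lm^2\eps/(h\ell)$ on $[b_n,c_n]$. Write $P=P_n(t,y_n)$. By \eqref{eq:out}, $d(t)\ge P/2$ once $P\ge C\Lm\ell$. On the support,
\[
|B|\lesssim P'+\Lm^5\ell+Q_{n+1}(\ell+\tau P).
\]
For $\delta=\ell(h/\tau)^{1/2}$, the last integral in \eqref{eq:avg} is therefore $\lesssim\Lm\ell/\delta+T$. The whole right side is $\lesssim\Lm^3K\tau^{1/2}+\Lm^2\eps T\lesssim\Lm_{n+1}^{-2}$.

At time $b_n$ we add the sheet. It is a product of smooth bumps of total mass $\mathfrak m\in[0,10\Lm^2\ell V]$, supported in
\[
|y-y_n+0.05V\tau|\le V\tau/\Lm,\qquad|w-0.4V|\le V/\Lm,\qquad|p-1-A(b_n,y_n)|\le1/\Lm .
\]
Assume \eqref{eq:ref1} and $|B_y|\le Q_{n+1}$ as bootstrap hypotheses. Then the sheet is returning, and its $C^1$ norm is $\lesssim\Lm^6\ell(V\tau)^{-2}\le\ell^{0.9}$. Since $|w|\lesssim V$ on its support, $|B[f^s]|\lesssim\Lm^4\ell$. Together with (ii), (iv) and \eqref{eq:easy}, this improves both hypotheses. So the solution reaches $c_n$ for every $\mathfrak m$ in the given range.

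The number $B_{n+1}(y_{n+1})$ depends continuously on $\mathfrak m$. For $\mathfrak m=0$ it equals $(\varphi+o(1))\Lm^2\ell>0$. Every particle of the sheet crosses $y_{n+1}$ with speed at most $V$, so $R[f^s](c_n,y_{n+1})\ge0.9\,\mathfrak m/V$. Hence the number is negative for the largest $\mathfrak m$. We choose $\mathfrak m$ so that it vanishes.

The first two bounds in \eqref{eq:adm1} for $B_{n+1}$ follow from the estimates above. For $|y-y_{n+1}|\le3\ell_{n+1}$, all contributions to $B_{n+1}'$ other than \eqref{eq:profile} are $O(\Lm_n^2)$. This proves \eqref{eq:adm2} for $n+1$.

\step{Step VI: Second derivatives}
Both bunches satisfy the hypotheses of Lemma \ref{lem:C2} with $J=r^{-3}$. The finite number $M=\sup|B_{yy}|$ therefore obeys
\[
M\lesssim\ell^{-C_0}+r^{-C}\big(\delta(1+M)+\delta^{-1}\big),
\]
where $C$ is independent of $C_0$ and $N$. We take $\delta=r^{C+1}$ and absorb $M$, which gives $M\le r^{-2C-2}$. This completes (iii). Using the same bound for $R_{yy}$ and $\ell_{n+1}\le r^2$, we obtain the last bound in \eqref{eq:adm1} if $C_0$ is large.
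\end{proof}

\section{Singularity formation}

\subsection{Proof of Theorem \ref{thm:main}}
Iterate Proposition \ref{prop:stage}, and let $T_*=\lim s_n$. By \eqref{eq:hier},
\begin{equation}\label{eq:rest}
T_*-s_n\lesssim\Lm_n^{-4/5}.
\end{equation}
It remains to realize all the auxiliary problems within a single Cauchy problem. The point is that particles to the left of $\underline y_n$ do not affect the fields to its right. We keep the solution fixed on the right and construct the rest by a fixed point argument.

\step{Step I: The active region}
Let $A^{\rm free}=\int^yB_1-2\sum_nP_n$. By \eqref{eq:hier}, $V_n\tau_n^{-k}$ is summable for every $k$. So the initial fields of $A^{\rm free}$ belong to $C_c^\infty$. Given a current $j$, let $A[j]$ solve the field equations in \eqref{eq:sys} with this current and the initial data of $A^{\rm free}$. Define
\[
\calA=\bigcup_n\,[c_{n-1},c_n)\times[\underline y_n,\infty).
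\]
The sequence $\underline y_n$ is increasing. Backward light rays from $\calA$ therefore remain in $\calA$, and $A[j]|_\calA$ depends only on $j|_\calA$.

Let $j^\sharp$ be the current of the $n$-th auxiliary solution for $t\in[c_{n-1},c_n)$, and let $A^\sharp=A[j^\sharp]$. On the $n$-th piece of $\calA$, the field $A^\sharp$ equals the $n$-th auxiliary field, apart from later pulses and an additive constant. Indeed, $R$ is the same by the definition of $B_n$. Earlier bunches do not contribute to $L$, since they have moved to the left of $\underline y_n$. The later pulses do not reach $y\le y_n+V_n$ before $c_n$, so they do not meet the particles. We fix the constants in the auxiliary problems so that the potentials agree.

\step{Step II: A class of fields}
Let $\Omega_1=[0,T_*)\times\R$ and $\Omega_n=\{t\ge s_n,\ y\ge y_n-V_n\}$ for $n\ge2$. These sets decrease. Let $\calK$ consist of the potentials $A=A^{\rm free}+a\in C^1(\Omega_1)$, with $a=a_t=0$ at $t=0$, which satisfy the following for all $n$:
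\begin{enumerate}
\item[(K0)] $A=A^\sharp$ on $\calA$;
\item[(K1)] $|a_t|+|a_{ty}|+|a_{tt}|\le\ell_n^{1/4}$ in $\Omega_n$;
\item[(K2)] $|B_y|\le Q_n$ for $t\le s_n$, and outside $\Omega_n$;
\item[(K3)] $|B(s_n,y)|\le\Lm_n^{1/3}V_n$ for $|y-y_n|\le V_n$;
\item[(K4)] $|B_{yy}|\le r_n^{-C_1}$ for $t\le s_n$, where $C_1$ is a large constant.
\end{enumerate}
Higher derivatives are understood in $L^\infty$. The set $\calK$ is convex, and it is compact in $C^1_{\rm loc}(\Omega_1)$.

For $A\in\calK$, take the $m$-th auxiliary emitter at time $s_m$ and the $m$-th auxiliary sheet at time $b_m+0.4\tau_m$. At these times they lie in $\calA$. Transport them forward and backward by the field $A$, and call the resulting two bunches \textit{generation $m$}. Let $f$ be the sum of all generations and $j$ its current. We will find a fixed point of the map $\mathcal T:A\mapsto A[j]$.

\step{Step III: Characteristics}
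By (K1), $v=1+o(1)$ on the supports. By (K0), (K2) and Proposition \ref{prop:stage}(i), the description of the three kinds of characteristics applies on each $[b_n,s_{n+1}]$. For $|y-y_n|\le V_n$ and $t\in[s_n,b_n]\cup[s_{n+1},T_*)$, conditions (K1) and (K3) give
\begin{equation}\label{eq:coast}
|B|\lesssim\Lm_n^{1/3}V_n,\qquad|F_t|\lesssim\ell_n^{1/4}.
\end{equation}
Here we used that the later pulses and their first derivatives are smaller than $\ell_n$. By \eqref{eq:rest}, velocities change by $o(V_n)$ during these times, and particles move by $o(V_n)$.

Going forward, generation $m$ is outgoing or returning on $[b_m,s_{m+1}]$. Afterwards it has $w\le-V_m/2$ and stays in $\Omega_m\setminus\Omega_{m+1}$.

Going backward, the sheet $m$ stays to the left of $\underline y_m$ on $[s_m,b_m]$, with $w=(0.4+o(1))V_m$. Thus all of generation $m$ is incoming on $[b_{m-1},s_m]$. On $[s_{m-1},b_{m-1}]$ it stays to the left of $\underline y_{m-1}$, with $w=(1+o(1))V_{m-1}$. It is then incoming on $[b_{m-2},s_{m-1}]$, and we continue by induction. In particular,
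\begin{equation}\label{eq:nonres}
w\gtrsim V_n\quad\text{on }[0,s_n]\quad\text{for the sheet $n$ and for all generations }m>n .
\end{equation}

Each characteristic visits $\calA$ during a single time interval, and the same holds in the auxiliary problem. Inside $\calA$ the two fields agree on the supports. Hence
\begin{equation}\label{eq:agree}
j=j^\sharp\quad\text{on }\calA .
\end{equation}

Jacobians are at most $2$ during the pulses. On the intervals in \eqref{eq:coast}, for a particle with $|w|\gtrsim V_n$, Lemma \ref{lem:frame} applies with $z_0\approx V_n$, $z_1\approx\Lm_n^{1/3}V_n$ and $Q\approx Q_{n+1}$. It gives a Jacobian at most $\Lm_{n+1}^C$. Multiplying over the stages, generation $m$ has Jacobians at most $\Lm_{m+1}^C$, except for the emitter during $[s_m,b_m]$. By Proposition \ref{prop:stage}(iii),
\begin{equation}\label{eq:C1}
\sup_{t<T_*}\nrm{f_m^s(t)}_{C^1}+\sup_{t\le s_m}\nrm{f_m^e(t)}_{C^1}\le\ell_m^{1/2}.
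\end{equation}

\step{Step IV: Closing the estimates}
We check that $\mathcal TA\in\calK$. Condition (K0) follows from \eqref{eq:agree}. Generations $m<n$ lie to the left of $\Omega_n$ for $t\ge s_n$, and so do not contribute to $j$ or $L$ there. The others have $\sum_{m\ge n}(\nrm{f_m^e}+\nrm{f_m^s})\lesssim\ell_n^{1/2}$. Thus \eqref{eq:easy} gives (K1).

For (K2), the contributions to $R_y$ are of four types.
\begin{itemize}
\item The sheet $m$, and the emitter $m$ before $s_m$, contribute $\lesssim\ell_m^{1/2}$, by \eqref{eq:C1}.
\item On $[s_m,b_m]$, the emitter contributes $\lesssim\Lm_{m+1}^2|\log r_m|$, and only inside $\Omega_m$.
\item On $[b_m,c_m]$, it contributes $\lesssim\Lm_{m+1}^{-2}$, by Proposition \ref{prop:stage}(iv).
\item After $c_m$ it has $|w|\ge V_m/2$. By Lemma \ref{lem:avg}, it contributes $\lesssim\nrm{f_m^e}/V_m\le\ell_m$.
\end{itemize}
For $t\le s_n$, or outside $\Omega_n$, terms of the second type occur only for $m<n$. Adding the free wave and $L_y$, the total is $o(Q_n)$. This is (K2).

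Condition (K3) is immediate for $n=1$. For $n\ge2$, omit the emitter $n-1$. By the same list, the remaining field at time $s_n$ has Lipschitz constant at most $Q_{n-1}=\Lm_n^{3/10}$. The omitted field is $\lesssim\Lm_{n-1}^2\eps_{n-1}\le\ell_n^{1/4}$, by \eqref{eq:easy}. Since $|B(s_n,y_n)|\le\ell_n$, we obtain (K3).

For (K4), work on $[0,s_n]$. The bunches in \eqref{eq:nonres} contribute $\lesssim Q_nV_n^{-1}\sum_{m\ge n}\ell_m^{1/2}\le1$, by the last assertion of Lemma \ref{lem:C2}. The other $2n-1$ bunches satisfy its hypotheses with $J=r_n^{-C}$. By \eqref{eq:absorb}, the new field obeys
\[
|B_{yy}|\le r_n^{-C'}\big(\delta r_n^{-C_1}+\delta^{-1}\big),
\]
with $C'$ independent of $C_1$. Taking $\delta=r_n^{C'+1}$ and $C_1=2C'+2$ gives (K4).

The same estimates apply to $j^\sharp$, which consists of the auxiliary bunches on their own time intervals. For (K4), we use Proposition \ref{prop:stage}(iii). Hence $A^\sharp\in\calK$, and $\calK$ is not empty.

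\step{Step V: Conclusion}
The map $\mathcal T$ is continuous. Indeed, convergence in $C^1_{\rm loc}$ together with (K2) gives convergence of the characteristics, and the series defining $j$ converges uniformly. By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point $A$.

By (K1) and (K4), $B_y$ is continuous, so the flow is $C^1$. By \eqref{eq:C1}, the series defining $f$ converges in $C^1$ on each $[0,s_n]$. The fields are then $C^1$ by \eqref{eq:sys}. We have obtained a classical solution on $[0,T_*)$, which is unique by Section \ref{subsec:lwp}. Its densities, fields and supports are uniformly bounded.

At $t=0$, generation $m$ has $C^1$ norm at most $\ell_m^{1/2}$. By Lemma \ref{lem:C2} and (K4), its $W^{2,\infty}$ norm is at most $r_{m+1}^{-C}\le\ell_m^{-C_2}$, with $C_2=3CN^2$. By interpolation, its $C^{1,\alpha}$ norm is
\[
\lesssim\ell_m^{(1-\alpha)/2-\alpha C_2},
\]
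which is summable for small $\alpha>0$. The change of variables $p=v_2+A(0,x)$ is smooth, so $f_{\pm,0}\in C_c^{1,\alpha}$.

Finally, (K0) and Proposition \ref{prop:stage}(i) give
\[
B_y(s_n,y_n)\ge\Lm_n^2/2\longrightarrow\infty,\qquad s_n\longrightarrow T_* .
\]
This proves Theorem \ref{thm:main}.\qed

\subsection{Further discussion: three dimensions}
Multiply $f_\pm$ by a smooth, even, compactly supported probability density in $v_3$, and take the electromagnetic field $(0,E_2,0)$, $(0,0,B)$. This gives a solution of the three-dimensional nonrelativistic Vlasov--Maxwell system which is independent of $x_2$ and $x_3$. Its support in $x_1$ is bounded up to $T_*$, so it can be periodized. Theorem \ref{thm:main} therefore also gives a classical solution on a three-dimensional torus, with $C^{1,\alpha}$ initial densities and smooth initial fields, whose $C^1$ norm is unbounded in finite time. The data we construct are not shown to lie in the Sobolev classes of \cite{Wol,Deg,Asa}, and singularity formation in those classes is not settled here.

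\end{document}
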